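# The sharp Hardy uncertainty principle for Schrödinger equations with variable coefficients, and two counterexamples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hardy's uncertainty principle, with its sharp constant, for $\partial_tu=i(\operatorname{div}(A\nabla u)+Vu)$ when $A$ is Lipschitz, $|x||\nabla A|\to0$ at infinity, and $V(x)$ is real and bounded. No nontrapping, global smallness or structural condition is needed. Gaussian uniqueness persists when $\limsup|x||\nabla A|$ is small. If this quantity is merely finite and $n\ge3$, uniqueness can fail at any prescribed rate $e^{-|x|^\gamma}$. This answers a question of Federico, Li and Yu. We also show that the principle is false for general bounded time-dependent potentials: even for the Laplacian with a real potential, a nonzero solution can be compactly supported at two times. For sufficiently smooth solutions it holds again.

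## 1. Introduction

We study solutions $u\in C([0,1];L^2(\mathbb R^n))$ of
$$\partial_tu=i(L+V)u,\qquad L=\operatorname{div}(A(x)\nabla).\tag{1.1}$$
Here $A$ is real and symmetric, $\Lambda^{-1}I\le A\le\Lambda I$, and $V=V(t,x)$ is bounded. Put $\rho(x)^2=A(x)^{-1}x\cdot x$. The question is whether
$$e^{\alpha\rho^2}u(0)\in L^2,\qquad e^{\beta\rho^2}u(1)\in L^2\tag{1.2}$$
forces $u\equiv0$.

### Previous results

For $A=I$, Escauriaza, Kenig, Ponce and Vega [4, 5] proved that it does when $\alpha\beta>1/16$. They assume one of the following:

- $V=V_1(x)+V_2(t,x)$, with $V_1$ real and $V_2$ of Gaussian decay;
- $\|V\|_{L^1_tL^\infty(|x|>R)}\to0$ as $R\to\infty$.

Uniqueness fails at $\alpha\beta=1/16$ [5], even for real compactly supported potentials (Fu and Sun [9]).

For variable $A$, Federico, Li and Yu [7] assume that $A\in C_b^3$, that $\sup_{\mathbb R^n}|x||\nabla A|$ is small, and that $V=V(x)$ is real. They prove uniqueness under decay faster than every $e^{-k|x|^3}$. They ask whether global smallness can be replaced by
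$$\limsup_{|x|\to\infty}|x||\nabla A|\ll1,\qquad\text{or even by}\qquad\limsup_{|x|\to\infty}|x||\nabla A|<\infty .$$

Fanelli, Song, Wang, Zheng and Zhou [6], who also allow magnetic fields, lowered the rate to $e^{-|x|^{2+\delta}}$. They assume that $\langle x\rangle^3|\nabla^jA|$ is globally small for $j=1,2,3$.

Both papers reach a Gaussian rate, with a nonsharp constant, only for block matrices that split off one variable. For $n\ge2$, such a matrix has $|x||\nabla A|$ bounded only if it is constant.

### New results

**Theorem 1.** *Let $\alpha,\beta>0$ and $\alpha\beta>1/16$. There is $\varepsilon=\varepsilon(n,\Lambda,\alpha,\beta)>0$ with the following property. Suppose that $A$ is Lipschitz and that, for some $R_0\ge0$,*
$$|x||\nabla A(x)|\le\varepsilon\quad\text{for a.e. }|x|>R_0.\tag{1.3}$$
*Let $V$ be complex with $|V|\le M$, and let $u$ satisfy (1.1) and (1.2). Assume one of the following.*

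*(a) $V=V_1(x)+V_2(t,x)$, with $V_1$ real and bounded and $\langle x\rangle^jV_2\in L^\infty$ for every $j$.*

*(b) $u\in L^2((0,1);H^K)$ or $\langle x\rangle^Ku\in L^2((0,1)\times\mathbb R^n)$. Here $K\le C(n,\Lambda)(1+M^2)$ is an integer determined by $n,\Lambda,M$.*

*Then $u(t,x)=0$ for $|x|>7\Lambda R_0$ and all $t$ in a nonempty open interval. If $R_0=0$, or if $V$ is real and independent of $t$ on $\{|x|\le7\Lambda R_0\}$, then $u\equiv0$.*

In particular, **if $A$ is Lipschitz, $|x||\nabla A|\to0$, and $V=V(x)$ is real and bounded, then (1.2) with $\alpha\beta>1/16$ implies $u\equiv0$.**

Taking $\alpha=\beta=1$ answers the first question of [7] affirmatively, at the Gaussian rate. The metric may have trapped geodesics and need not converge at infinity. By the examples above, the condition $\alpha\beta>1/16$ is optimal. For $n\ge3$, Lipschitz continuity cannot be weakened to Hölder continuity, because of Filonov's compactly supported eigenfunction [8].

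The second question of [7] has a negative answer, already for stationary solutions.

**Theorem 2.** *Let $n\ge3$ and $\gamma>0$. There are a smooth, real, symmetric, uniformly elliptic $A$, a smooth real $V(x)$, and a smooth $u\not\equiv0$ on $\mathbb R^n$ such that $Lu+Vu=0$ and*
$$|\nabla^jA|\le C_j\langle x\rangle^{-j}\ \ (j\ge0),\qquad|V|\le C\langle x\rangle^{-2},\qquad|u|\le Ce^{-|x|^\gamma}.$$

Examples with such decay were known on the cylinder $\mathbb T^2\times\mathbb R$ (Krymskii, Logunov and Pagano [11]; Davey and Jeznach [3]).

Finally, boundedness of $V$ alone is not enough, either in Theorem 1 or in the theorem of [5].

**Theorem 3.** *Let $n\ge1$ and let $K\ge0$ be an integer. There are a real $V\in L^\infty([0,1]\times\mathbb R^n)$ and a nonzero solution of $\partial_tu=i(\Delta+V)u$ such that $u(0)$ and $u(1)$ are compactly supported and*
$$\sup_t\big(\|u(t)\|_{H^K}+\|\langle x\rangle^Ku(t)\|_{L^2}\big)<\infty .$$

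Thus for $A=I$ the sharp Hardy principle holds for every bounded potential in the class of $H^\infty$ solutions, and in no fixed class $H^K$.

Case (b) requires no decay of $V$. With $R_0=0$, it therefore applies to two bounded solutions of $i\partial_tu+Lu=F(u)$, with $F$ locally Lipschitz, whose difference lies in $C([0,1];H^\infty)$. This includes solutions that do not vanish at infinity.

We do not treat magnetic fields or the block matrices of [6, 7]. We cover the second class of potentials in [5] only under (b). We do not know whether Theorem 2 holds for $n=2$.

### Methods

The commutator method, the expression $a''-3a'^2/(2a)+32a^3$, and the idea of improving a Gaussian rate step by step come from [4, 5]. The iteration in [5] uses translated weights, which are not available here. We replace it by a continuity argument with centred weights. These weights are constant on a ball, so trapping inside the ball plays no role.

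Regularizing by a function of the Hamiltonian follows [4], and we use finite propagation speed as in [2]. The last step of Theorem 1 uses the elliptic extension of [12].

Theorem 2 uses the mode switching of Pliś and Miller [13, 15]. Theorem 3 uses a potential of Wigner–von Neumann type [14]. It also recovers a real potential from the continuity equation, as is done in [9].

Besides textbook facts, we use one result [1; 10, Theorem 17.2.6]. Consider a second order elliptic equation with real Lipschitz leading coefficients and bounded lower order coefficients on a connected open set. A solution that vanishes on a nonempty open subset vanishes identically.

## 2. A weighted inequality

Write $P=i\partial_t+L$, so that (1.1) reads $(P+V)u=0$. Let $|\xi|_A^2=A\xi\cdot\bar\xi$. The norm $\|\cdot\|$ is that of $L^2(\mathbb R^n)$, and $\iint$ is taken over $(0,1)\times\mathbb R^n$. A *test function* is an element of $C_c^\infty([0,1]\times\mathbb R^n)$; it need not vanish at $t=0,1$.

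In Sections 2–4 we assume (1.3) with $\varepsilon$ small. In Sections 2 and 3, $C$ and $O(\cdot)$ depend only on $n$ and $\Lambda$, while $C'$ may depend on other fixed quantities.

### 2.1. The weights

Fix an even $\eta\in C_c^\infty(B_{1/2})$ with $\eta\ge0$ and $\int\eta=1$. Define
$$B(x)=\int A(x+|x|z)^{-1}\eta(z)\,dz,\qquad q(x)=B(x)x\cdot x .$$
Then $\Lambda^{-1}|x|^2\le q\le\Lambda|x|^2$ and $|\nabla^jq|\le C_j|x|^{2-j}$.

For $|x|>2R_0$, the oscillation of $A$ on the ball of radius $|x|/2$ about $x$ is $O(\varepsilon)$. Hence $B=A^{-1}+O(\varepsilon)$ and $\nabla^jB=O(\varepsilon|x|^{-j})$ for $j=1,2$. Put $X_0=A\nabla q$ and $\Gamma=|\nabla q|_A^2$. In this region we obtain
$$\begin{gathered}q=(1+O(\varepsilon))\rho^2,\qquad X_0=2x+O(\varepsilon|x|),\qquad\nabla X_0=2I+O(\varepsilon),\\ x\cdot\nabla q=(2+O(\varepsilon))q,\qquad\Gamma=(4+O(\varepsilon))q,\qquad\nabla\Gamma=4\nabla q+O(\varepsilon|x|).\end{gathered}\tag{2.1}$$

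Fix $\tau>16\Lambda R_0^2$, so that $q\ge\tau$ implies $|x|>4R_0$. Let $\chi\in C^5(\mathbb R)$ be nondecreasing, with $\chi(s)=(s-1)_+^6$ for $s\le3/2$ and $\chi(s)=1$ for $s\ge2$. Put
$$\theta=\chi(q/\tau),\qquad Q=2\tau+\int_{2\tau}^q\chi(s/\tau)\,ds .$$
Thus $Q$ is constant on $\{q\le\tau\}$, and $\max(q,\tau)\le Q\le\max(q,2\tau)$.

Our weights are
$$\phi(t,x)=a(t)\Psi(Q(x))+\mu t^2 .$$
Here $a>0$ is smooth, $\mu\ge0$, and $\Psi$ is smooth on $[0,\infty)$ with
$$\Psi(0)=0,\qquad0<\Psi'\le2,\qquad|s^j\Psi^{(j+1)}(s)|\le C\Psi'(s)\quad(j=1,2,3).\tag{2.2}$$

Let $h=a\Psi'(Q)\theta$, so that $\nabla\phi=h\nabla q$. We regard $h$ as a function of $(t,q)$. On $\{q>\tau\}$ put $d=\sqrt q-\sqrt\tau$. Since $|\chi^{(j)}(s)|\le C\chi(s)(s-1)^{-j}$ and $\chi'\ge0$,
$$|\nabla^jh|\le\frac{Ch}{d^j}\ \ (j\le3),\qquad|h_q|\le\frac{Ch}{d\sqrt q},\qquad h_q\ge a\Psi''(Q)\theta^2,\qquad\theta\le C\Big(\frac d{\sqrt q}\Big)^6.\tag{2.3}$$

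For $\nu>0$ define the time cutoff
$$\omega(t)=1-\frac{\cosh\nu(t-\frac12)}{\cosh(\nu/2)} .$$
It vanishes at $t=0,1$ and satisfies $\omega'^2\le-\omega''=\nu^2(1-\omega)$.

Since $X_0$ is only Lipschitz, we mollify it at a variable scale. On $\{q>\tau\}$ let
$$\ell=\sqrt{\frac\omega\Lambda}\;\frac d{1+d\sqrt a},\qquad X(t,x)=\int X_0(x+\ell z)\eta(z)\,dz .$$
We have $\ell\le\min(d,|x|)$, $h\ell^2\le2\omega$ and $|\nabla^j\ell|\le C_j\ell d^{-j}$. The mollification reproduces $2x$, and $X_0-2x$ has Lipschitz constant $O(\varepsilon)$ on the ball involved. Therefore
$$\begin{gathered}|X-X_0|\le C\varepsilon\ell,\qquad\nabla X=2I+O(\varepsilon),\qquad|\nabla^jX|\le C\ell^{1-j}\ \ (j=2,3),\\ |X_t|\le C\varepsilon\ell\Big(\frac{|\omega'|}\omega+\frac{|a'|}a\Big).\end{gathered}\tag{2.4}$$

Put $Y=hX$ and $Z=A\nabla\phi-Y=h(X_0-X)$, both extended by zero to $\{q\le\tau\}$. By (2.3) and (2.4),
$$|\nabla^jY|\le Ch\frac{\sqrt q}{d}\,\ell^{1-j}\qquad(j=1,2,3).$$
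So $Y(t)\in C^3$ for $0<t<1$, and
$$\begin{gathered}|\operatorname{div}Y|\le Ca,\qquad\omega|L\operatorname{div}Y|\le C(a^2+\tau^{-2}),\\ |Z|\le C\varepsilon\sqrt{\omega h},\qquad|\operatorname{div}Z|\le C\varepsilon a.\end{gathered}\tag{2.5}$$

Finally let $U=2Y\cdot\nabla(h^2\Gamma)$. By (2.1)–(2.4),
$$\begin{aligned}U&=32a^3q\,\Psi'(q)^2\big(\Psi'(q)+2q\Psi''(q)+O(\varepsilon)\Psi'(q)\big)&&\text{if }q\ge2\tau,\\ |U|&\le C\tau a^3&&\text{if }q\le2\tau .\end{aligned}\tag{2.6}$$

### 2.2. The inequality

Let $S=\phi_t-i(2Y\cdot\nabla+\operatorname{div}Y)$, which is symmetric. Define the pointwise quadratic form
$$\begin{aligned}\mathcal E(f)={}&|Sf|^2+(8-C\varepsilon)h|\nabla f|_A^2+4a\Psi''(Q)\theta^2|X\cdot\nabla f|^2+(\phi_{tt}+U)|f|^2\\&+8\frac{a'}ah\operatorname{Im}(\bar f\,x\cdot\nabla f)-C\varepsilon\frac{|a'|}ah|x||f||\nabla f| .\end{aligned}$$

**Lemma 4.** *For a suitable $C$, every test function $v$ satisfies, with $f=e^\phi v$,*
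$$\iint\Big[\omega\,\mathcal E(f)+\Big(\frac{\nu^2}4(1-\omega)-C(a^2+\tau^{-2})\Big)|f|^2\Big]\le\frac\nu2\big(\|f(0)\|^2+\|f(1)\|^2\big)+C\iint e^{2\phi}|Pv|^2 .$$

*Proof.* We have $f_t=Sf+iTf+G$, where
$$T=L+h^2\Gamma,\qquad G=-ie^\phi Pv-i(2Z\cdot\nabla+\operatorname{div}Z)f .$$
Let $H=\|f\|^2$ and $D=(Sf,f)$. Then
$$H'=2D+2\operatorname{Re}(G,f),\qquad D'=\mathcal C+2\|Sf\|^2+2\operatorname{Re}(G,Sf),$$
where $\mathcal C=(S_tf,f)+2\operatorname{Re}(iTf,Sf)$.

Multiply the second identity by $\omega$, integrate by parts in $t$, and use the first identity. Since $D$ is bounded, this gives
$$\int_0^1\Big[\omega(\mathcal C+2\|Sf\|^2)-\frac{\omega''}2H\Big]dt=-\frac12\big[\omega'H\big]_0^1+\int_0^1\operatorname{Re}(G,\omega'f-2\omega Sf)\,dt.\tag{2.7}$$
The boundary term is at most $\frac\nu2(H(0)+H(1))$. By (2.5),
$$\begin{aligned}|G|\,|\omega'f-2\omega Sf|\le{}&\omega|Sf|^2+Ce^{2\phi}|Pv|^2+C\varepsilon\omega h|\nabla f|^2\\&+\big((\tfrac18+C\varepsilon)\omega'^2+Ca^2\big)|f|^2 .\end{aligned}$$

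Integration by parts in $x$, which uses only one derivative of $A$, gives
$$\begin{aligned}\mathcal C=\int\Big[&4\operatorname{Re}\big(A_{jk}\,\partial_kY_l\,\partial_jf\,\partial_l\bar f\big)-2(Y\cdot\nabla A_{jk})\,\partial_jf\,\partial_k\bar f\\&+2\operatorname{Im}\big(\bar f\,(Y_t+A\nabla\phi_t)\cdot\nabla f\big)+(\phi_{tt}+U-L\operatorname{div}Y)|f|^2\Big]dx .\end{aligned}$$
The first line of the integrand equals
$$4h_q\operatorname{Re}\big[(X_0\cdot\nabla f)(X\cdot\nabla\bar f)\big]+(8+O(\varepsilon))h|\nabla f|_A^2 .$$
Since $|h_q||X||X-X_0|\le C\varepsilon h$, we may replace $X_0$ by $X$ here. We then use $h_q\ge a\Psi''\theta^2$.

Next,
$$Y_t+A\nabla\phi_t=\frac{a'}ah(X+X_0)+hX_t=\frac{a'}ah\big(4x+O(\varepsilon|x|)\big)+O\big(\varepsilon|\omega'|\sqrt{h/\omega}\big).$$
The last error contributes at most $C\varepsilon(\omega h|\nabla f|^2+\omega'^2|f|^2)$ to the integrand of $\omega\mathcal C$. The term $L\operatorname{div}Y$ is bounded in (2.5).

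Insert these estimates in (2.7). The terms containing $\omega'^2$ total at most $-\frac14\omega''|f|^2$, and the lemma follows. ∎

### 2.3. Approximation

For a continuous real function $\phi$ put
$$[u]_\phi^2=\|e^{\phi(0)}u(0)\|^2+\|e^{\phi(1)}u(1)\|^2+\iint e^{2\phi}(|u|^2+|Pu|^2).$$

**Lemma 5.** *Suppose $\phi(t,y)\le\psi(t,x)+C'$ whenever $|x-y|\le1$. Let $u\in C([0,1];L^2)$ satisfy $Pu\in L^2_{t,x}$ and $[u]_\psi<\infty$. Then $u$ is a limit of test functions in the norm $[\cdot]_\phi$.*

*Proof.* Fix an even $g$ with $g(0)=1$ and $\hat g\in C_c^\infty(\mathbb R)$. Put
$$J_\delta=g(\delta\sqrt{-L})=\frac1{2\pi}\int\hat g(s)\cos(\delta s\sqrt{-L})\,ds .$$
The operators $J_\delta$ and $\nabla J_\delta$ are bounded on $L^2$. By finite propagation speed for the wave equation, they enlarge supports by $O(\delta)$.

Decomposing into small cubes, we see that for small $\delta$ they map $L^2(e^{2\psi(t)})$ boundedly to $L^2(e^{2\phi(t)})$, uniformly in $t$. For $J_\delta$ the bound is also uniform in $\delta$. Moreover $J_\delta$ commutes with $P$ and tends strongly to the identity on $L^2$. Density and dominated convergence give $[J_\delta u-u]_\phi\to0$.

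Since $e^\phi\nabla J_\delta u\in L^2_{t,x}$, we can cut off $J_\delta u$ in $x$ with arbitrarily small error. The domain of $L$ is $H^2$, so the resulting compactly supported function lies in $L^2_tH^2_x\cap H^1_tL^2_x$. It can therefore be approximated by test functions. ∎

## 3. Gaussian decay at intermediate times

**Proposition 6.** *Let $u$ solve (1.1), and assume (a) or (b). Let $0<\gamma\le1$, and suppose that $e^{\gamma'q}u(0)$ and $e^{\gamma'q}u(1)$ lie in $L^2$ for some $\gamma'>\gamma$. Then $e^{\gamma q}u\in L^2_{t,x}$.*

*Proof.* **Step 1: truncated weights.** Take $\tau=1+16\Lambda R_0^2$, $a\equiv1$, $\mu\ge1$ and $\nu^2=4\mu$. For $N\ge k\ge4$ and $0\le\gamma\le1$, define $\Psi$ by
$$\Psi'(s)=m_1+m_2,\qquad m_1=\frac k{k+s},\qquad m_2=\gamma\Big(1+\frac sN\Big)^{-2/5}\Big(1+\frac s{N^{10}}\Big)^{-1}.$$
Then (2.2) holds with an absolute constant. Also
$$-\Psi''\le\frac{2\Psi'}{k+s}\le\frac{2\Psi'^2}{k}.$$
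By (2.5), $|2Y\cdot\nabla f|\le|Sf|+(2\mu+C)|f|$. Hence
$$4\Psi''\theta^2|X\cdot\nabla f|^2\ge-\frac2k|2Y\cdot\nabla f|^2\ge-\frac4k|Sf|^2-\frac4k(2\mu+C)^2|f|^2 .$$
Choose $k=\lceil4(2\mu+C)^2/\mu\rceil$. Then $\mathcal E(f)\ge(\mu+U)|f|^2$.

We claim that $U\ge-C$ outside a compact set independent of $N$. Let $q\ge2\tau$ and $m=\Psi'(q)$. By (2.6), $|U|\le Cqm^3$. Also $qm_1^3\le1$ for $q\ge k^{3/2}$. There are three cases.

- If $m_1\ge m/25$, then $qm^3\le C$ for such $q$.
- If $q\ge N^{10}/100$, then $qm_2^3\le N^{6/5}q^{-1/5}\le3$, and again $qm^3\le C$.
- Otherwise $q\Psi''(q)\ge-m_1-0.41\,m_2\ge-0.45\,m$, so $U\ge0$ by (2.6).

This proves the claim. On the exceptional compact set, $U$ and $\phi$ are bounded independently of $N$.

Now take $\mu=C(1+M^2)$ with $C$ large, and put $K=2k$. For every potential $W$ with $|W|\le M$, Lemma 4 gives
$$\iint e^{2\phi}|v|^2\le C'\Big(\|e^{\phi(0)}v(0)\|^2+\|e^{\phi(1)}v(1)\|^2+\iint e^{2\phi}|(P+W)v|^2+\iint|v|^2\Big),\tag{3.1}$$
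with $C'$ independent of $N$.

For fixed $N$ the function $m_2$ is integrable, so $e^\phi$ is comparable to $\langle x\rangle^K$. By Lemma 5, (3.1) holds for every $v\in C([0,1];L^2)$ with $[v]_\phi<\infty$.

Suppose that
$$\langle x\rangle^Ku\in L^2_{t,x}.\tag{3.2}$$
Apply (3.1) with $v=u$ and $W=V$, and let $N\to\infty$. Since $\Psi(s)$ increases to $k\log(1+s/k)+\gamma s$, the proposition follows. It remains to prove (3.2).

**Step 2: case (a).** Enlarge $M$ so that $M\ge\|V_1\|_\infty+\|V_2\|_\infty$. Put $\mathcal H=-L-V_1+M\ge0$ and $\mathcal X=L^2(\langle x\rangle^{2K}dx)$. Finite propagation speed gives $\|\cos(s\sqrt{\mathcal H})\|_{\mathcal X\to\mathcal X}\le C'\langle s\rangle^K$. So every even Schwartz function $F$ satisfies
$$\|F(\sqrt{\mathcal H})\|_{\mathcal X\to\mathcal X}\le C'\int\langle s\rangle^K|\hat F(s)|\,ds.\tag{3.3}$$

Let $J_\delta=g(\delta\sqrt{\mathcal H})$, with $g$ as in Lemma 5. By (3.3), these operators are uniformly bounded on $\mathcal X$ for $\delta\le1$. For fixed $\delta$, so are the operators $e^{-it\mathcal H}J_\delta$ with $|t|\le1$.

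We have $(P+V_1)J_\delta u=-J_\delta(V_2u)$, with $u(0)\in\mathcal X$ and $V_2u\in L^\infty_t\mathcal X$. Duhamel's formula shows that $J_\delta u\in L^\infty_t\mathcal X$. We may thus apply (3.1) with $\gamma=0$, $W=V_1$ and $v=J_\delta u$. The right side is bounded uniformly in $\delta$, and letting $\delta\to0$ gives (3.2).

**Step 3: case (b).** Only the case $u\in L^2_tH^K$ needs proof. Let $w=\langle x\rangle/(1+\langle x\rangle/N)$, so that $w\ge1/2$ and $|\nabla w|\le1$. Put $I_j=\|w^{K-j}\nabla^ju\|$.

Integration by parts gives $I_j^2\le C'I_{j-1}(I_j+I_{j+1})$ for $1\le j<K$. By induction, $I_j\le\delta I_{j+1}+C'_\delta I_0$ for every $\delta>0$. Hence $I_1\le C'(I_0+I_K)$. The equation gives
$$(I_0^2)'\le C'I_0(I_0+I_1)\le C'(I_0^2+\|u\|_{H^K}^2).$$
The constants are independent of $N$. Gronwall's inequality and $N\to\infty$ give (3.2). ∎

## 4. Proof of Theorem 1

In this section $C$ may also depend on $\alpha$ and $\beta$.

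**Step 1: a path of Gaussian rates.** Fix $b_1\in(1/\beta,16\alpha)$ and a nondegenerate interval $[b_-,b_+]\subset(1/\alpha,16/b_1)$. Let $b_0\in[b_-,b_+]$ and $b_*=\max(1,b_+,b_1)$. For small $\varepsilon$, (1.2), (2.1) and Proposition 6 give
$$e^{q/b_0}u(0)\in L^2,\qquad e^{q/b_1}u(1)\in L^2,\qquad e^{q/b_*}u\in L^2_{t,x}.\tag{4.1}$$

Consider the following path of polynomials $w(t)$, all positive on $[0,1]$. First move linearly from the constant $b_*$ to $b_0(1-t)+b_1t$. Then follow
$$w(t)=b_0(1-t)^2+b_1t^2+2s\,t(1-t)$$
as $s$ decreases from $(b_0+b_1)/2$ towards $-\sqrt{b_0b_1}$. The limit, which is not part of the path, is
$$w_\infty=\big(\sqrt{b_0}(1-t)-\sqrt{b_1}\,t\big)^2 .$$
Along the path $w_\infty\le w\le b_*$, and the coefficients of $w$ are bounded.

The quantity $\frac12w'^2-ww''$ is nonnegative on the first part of the path and equals $2s^2-2b_0b_1$ on the second. Put $a=1/w$ and $\kappa=32-2b_+b_1>0$. Then
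$$a''-\frac{3a'^2}{2a}+32a^3=a^3\Big(32+\frac{w'^2}2-ww''\Big)\ge\kappa a^3,\qquad|a'|\le Ca^2,\quad|a''|\le Ca^3.\tag{4.2}$$

**Step 2: an estimate uniform along the path.** Fix any $\tau>16\Lambda R_0^2$. The constants $C_1,C_2,\dots$ may depend on $\tau$, $M$ and $u$, but not on $w$ or $N$. Take $\mu=0$ and
$$\Psi(s)=(1-\varepsilon)s+\frac{\varepsilon s}{1+s/N}.$$
Then (2.2) holds, $1-\varepsilon\le\Psi'\le1$, and $s\Psi''=O(\varepsilon)$. We use
$$|Sf|^2\ge-\frac{a'}a\operatorname{Re}(\bar fSf)-\frac{a'^2}{4a^2}|f|^2,\qquad\operatorname{Re}(\bar fSf)=a'\Psi(Q)|f|^2+2h\operatorname{Im}(\bar f\,X\cdot\nabla f).$$
Since $X=2x+O(\varepsilon|x|)$ and $|x\cdot\xi|\le\rho|\xi|_A$, we get
$$\begin{aligned}\mathcal E(f)\ge{}&(8-C\varepsilon)h|\nabla f|_A^2-(4+C\varepsilon)\frac{|a'|}ah\sqrt q\,|f||\nabla f|_A\\&+\Big[\Big(a''-\frac{a'^2}a\Big)\Psi(Q)+U-Ca^2\Big]|f|^2 .\end{aligned}$$
As $h\le a$, the first line is at least $-(\frac12+C\varepsilon)\frac{a'^2}aq|f|^2$. By (2.6) and (4.2), for $\varepsilon$ small in terms of $n,\Lambda,\alpha,\beta$,
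$$\mathcal E(f)\ge\Big(\frac\kappa2a^3q-Ca^2-C\tau a^3\mathbf 1_{\{q\le2\tau\}}\Big)|f|^2 .$$
This fixes $\varepsilon$. Since $a\ge1/b_*$, Lemma 4 now gives
$$\begin{aligned}\iint\Big[\frac\kappa2\omega a^3q+\frac{\nu^2}4(1-\omega)-C_1a^2\Big]|f|^2\le{}&\frac\nu2\big(\|f(0)\|^2+\|f(1)\|^2\big)\\&+C\iint e^{2\phi}|(P+V)v|^2+C_1\iint_{q\le2\tau}a^3|f|^2,\end{aligned}$$
with $C_1$ independent of $\nu$.

Because $w\ge w_\infty$, the functions $a$ are uniformly bounded near $t=0$ and $t=1$. As $\nu\to\infty$, the set $\{\omega\le1/2\}$ shrinks to these endpoints. Fix $\nu$, independently of $w$, so that the bracket is at least $1$ on that set. Where $\omega\ge1/2$, the bracket is at least $1$ unless $aq\le C_2$.

Put $\bar a=\max a$. On $\{aq\le C_2\}\cup\{q\le2\tau\}$ we have $\phi\le C_2+2\tau\bar a$. Therefore
$$\iint e^{2\phi}|v|^2\le C_3\Big(\|e^{\phi(0)}v(0)\|^2+\|e^{\phi(1)}v(1)\|^2+\iint e^{2\phi}|(P+V)v|^2+\bar a^3e^{4\tau\bar a}\iint|v|^2\Big).\tag{4.3}$$

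**Step 3: continuation along the path.** Suppose that $e^{(1-\varepsilon/2)aQ}u\in L^2_{t,x}$. Since $\phi\le(1-\varepsilon)aQ+\varepsilon aN$, Lemma 5 applies with $\psi=(1-\varepsilon/2)aQ$. So (4.3) holds for $v=u$.

The boundary terms are controlled by (4.1), because $a(0)\le1/b_0$ and $a(1)\le1/b_1$. Letting $N\to\infty$, we find
$$\iint e^{2aQ}|u|^2\le C_4\,\bar a^3e^{4\tau\bar a}.\tag{4.4}$$

The supposition holds at the start of the path, by (4.1). If (4.4) holds for $a$, then the supposition holds for every $\tilde a$ on the path with $(1-\varepsilon/2)\tilde a\le a$. Any point of the path is reached in finitely many such steps. Hence (4.4) holds along the whole path.

**Step 4: vanishing outside a ball.** Near the end of the path, $w=\delta+c_\delta(t-t_\delta)^2$, where $\delta\to0$, $c_\delta$ is bounded, and
$$t_\delta\to t_*=\frac{\sqrt{b_0}}{\sqrt{b_0}+\sqrt{b_1}} .$$
Thus $\bar a=1/\delta$. For small $\delta$ we have $a\ge5/(6\delta)$ when $|t-t_\delta|\le\delta$. By (4.4),
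$$\frac1{2\delta}\int_{|t-t_\delta|\le\delta}\int_{q\ge3\tau}|u|^2\,dx\,dt\le C_4\,\delta^{-4}e^{-\tau/\delta}\longrightarrow0 .$$
So $u(t_*)=0$ on $\{q\ge3\tau\}$. Letting $\tau\downarrow16\Lambda R_0^2$ gives $u(t_*)=0$ for $|x|>7\Lambda R_0$. As $b_0$ ranges over $(b_-,b_+)$, the time $t_*$ ranges over an open interval $\mathcal I$. This proves the first assertion.

If $R_0=0$, then $u(t_*)=0$, and $u\equiv0$ by uniqueness for the Cauchy problem.

**Step 5: the ball.** Suppose that $V=V(x)$ is real on $\Omega=\{|x|\le7\Lambda R_0\}$. The operator $\mathcal H=-L-V\mathbf 1_\Omega$ is self-adjoint and bounded below. Fix $t_*\in\mathcal I$. Then $u(t)=e^{-i(t-t_*)\mathcal H}u(t_*)$ for $t\in\mathcal I$.

Let $g\in L^2$ vanish on $\Omega$. The function $z\mapsto(e^{-iz\mathcal H}u(t_*),g)$ is holomorphic in the lower half-plane and continuous up to the real axis. It vanishes on a real interval, so it vanishes identically. The corresponding spectral measure is therefore zero. Hence $u_E=\mathbf 1_{(-\infty,E]}(\mathcal H)u(t_*)$ is supported in $\Omega$ for every $E$.

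The function $\cosh(y\sqrt{\mathcal H})u_E$ is annihilated by the elliptic operator $\partial_y^2+L+V\mathbf 1_\Omega$ on $\mathbb R^{n+1}$, and it vanishes for $x\notin\Omega$. Elliptic unique continuation gives $u_E=0$. Thus $u(t_*)=0$ and $u\equiv0$. ∎

## 5. Proof of Theorem 2

The notation of Sections 5 and 6 is independent of that above. We build an approximate solution on the cylinder $[1,\infty)\times S^{n-1}$, whose frequency is comparable to $2^s$ at height $s$. We then transfer it to $\mathbb R^n$ and remove the error exactly.

**Step 1: angular functions.** Use polar coordinates $(\vartheta,\omega)\in[0,\pi]\times S^{n-2}$ on $\Sigma=S^{n-1}$. Give $\Sigma$ a smooth metric $d\vartheta^2+f(\vartheta)^2d\omega^2$, with $f(\pi-\vartheta)=f(\vartheta)$ and $f(\vartheta)=\vartheta$ for $\vartheta\le1$. The two polar caps are then flat unit balls. Let $y\in\mathbb R^{n-1}$ denote Euclidean coordinates on either cap.

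Consider eigenfunctions of $-\Delta_\Sigma$ that depend only on $\vartheta$ and are even about the equator. By min–max comparison with the round metric, the $i$-th positive eigenvalue in this class is comparable to $i^2$. So for $j\ge1$ we can choose such an eigenfunction $Z_j$, equal to $1$ at the poles, with eigenvalue $\lambda_j^2$ and $\lambda_j\asymp2^j$. On the caps $Z_j=J(\lambda_jy)$, where $J$ is the radial solution of $\Delta J+J=0$ on $\mathbb R^{n-1}$ with $J(0)=1$.

Let $Y_j(\omega)$ be the zonal harmonic of degree $2^j$ on $S^{n-2}$, equal to $1$ at its pole. For $n=3$ this is $\cos(2^j\varphi)$. Its eigenvalue is $\mu_j\asymp4^j$.

For $F=Z_j$ and $F=Y_j$ we have
$$|F|+|\nabla F|\ge2^{-Cj},\qquad|\nabla^iF|\le2^{C_ij}.\tag{5.1}$$
To see this, regard $F$ as a function of its polar angle $\vartheta$, call its eigenvalue $\lambda^2$, and put $e=F^2+\lambda^{-2}F'^2$. Then $e\asymp1$ for $\vartheta\le c/\lambda$. The differential equation gives $|e'|\le Ce/\vartheta$ on $(0,\pi/2]$. This bounds $e$ above and below by powers of $2^j$. Higher derivatives are bounded by elliptic regularity.

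**Step 2: an exact solution outside a sequence of rings.** Choose a smooth $\lambda(s)\asymp2^s$ with $|\lambda^{(i)}|\le C_i\lambda$ and $\lambda=\lambda_j$ for $|s-j|\le1/4$. Put $H(s)=\int_1^s\lambda$. Let $b(\vartheta)\partial_\vartheta$ be a smooth vector field on $\Sigma$ equal to $y\cdot\nabla_y$ on both caps, and put
$$T=\partial_s-\frac{\lambda'}\lambda b(\vartheta)\partial_\vartheta,\qquad dm=\lambda^{n-2}\,ds\,d\mathrm{vol}_\Sigma .$$
Let $-\mathcal L_0$ be the operator associated with the form $\int(|TU|^2+|\nabla_\Sigma U|^2)\,dm$ and the measure $dm$. Then $\mathcal L_0=\mathcal M+f^{-2}\Delta_\omega$, where $\mathcal M$ acts in $(s,\vartheta)$ and has principal part $T^2+\partial_\vartheta^2$.

On the slab $|s-j|<1/4$ we have $\mathcal L_0=\partial_s^2+\Delta_\Sigma$, which annihilates $e^{-H}Z_j$.

Over a cap, change variables to $(z,y')=(H(s),\lambda(s)y)$. Then
$$T=\lambda\partial_z,\qquad\nabla_y=\lambda\nabla_{y'},\qquad dz\,dy'=\lambda^n\,ds\,dy .$$
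So the form becomes the Euclidean Dirichlet integral, and $\mathcal L_0$ annihilates $e^{-H}J(\lambda(s)y)$.

These functions agree on overlaps. They define a solution $U_0(s,\vartheta)$ of $\mathcal L_0U_0=0$ outside the rings
$$\{j+\tfrac14\le s\le j+\tfrac34,\ \ 1\le\vartheta\le\pi-1\}.$$
The argument for (5.1) also applies to $J(\lambda(s)y)$. Thus, for $j\le s\le j+1$,
$$|U_0|+|\nabla U_0|\ge2^{-Cj}e^{-H},\qquad|\nabla^iU_0|\le2^{C_ij}e^{-H}.\tag{5.2}$$

**Step 3: covering the rings.** Choose $\chi_1,\chi_2,\chi_3\in C_c^\infty((0,1)\times(0,\pi))$ with values in $[0,1]$. We require $\chi_1=1$ near $[\frac14,\frac34]\times[1,\pi-1]$, and $\chi_{i+1}=1$ near $\operatorname{supp}\chi_i$. For $j\le s\le j+1$, evaluate them at $(s-j,\vartheta)$ and set
$$\phi_j=-H+\kappa2^j(2\chi_2-1),\qquad U=(1-\chi_1)U_0+\chi_3e^{\phi_j}Y_j,$$
$$a=(1-\chi_3)f^{-2}+\chi_3\frac{\mathcal Me^{\phi_j}}{\mu_je^{\phi_j}},\qquad\mathcal L=\mathcal M+a\Delta_\omega .$$
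Fix $\kappa>0$ so small that $|\partial_s\phi_j|\asymp2^j$ and $\kappa2^j\le H/2$ for $j\ge2$.

All derivatives of $\phi_j$ are $O(2^j)$. So on $\operatorname{supp}\chi_3$,
$$e^{-\phi_j}\mathcal Me^{\phi_j}=(T\phi_j)^2+(\partial_\vartheta\phi_j)^2+O(2^j)\asymp4^j$$
for $j\ge j_0$, if $j_0$ is large. On $\{s\ge j_0\}$, the operator $\mathcal L$ is therefore uniformly elliptic, with all derivatives of its coefficients bounded. It is in divergence form with respect to $dm$, since $a$ does not depend on $\omega$.

We have $\mathcal LU_0=0$ outside the rings, and $\mathcal L(e^{\phi_j}Y_j)=0$ where $\chi_3=1$. So $\mathcal LU$ is supported in two sets.

- The first is $\operatorname{supp}\chi_1$. Near it $\chi_2=\chi_3=1$. The second term of $U$ is then the exact solution $e^{-H+\kappa2^j}Y_j$, and the error comes from the first term.
- The second is the closure of $\{0<\chi_3<1\}$. Near it $\chi_1=\chi_2=0$. The first term is then the exact solution $U_0$, and the error comes from $\chi_3e^{-H-\kappa2^j}Y_j$.

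In both cases the exact solution dominates by a factor $e^{\kappa2^j}$, up to powers of $2^j$. Increase $j_0$ if necessary. By (5.1) and (5.2), the function $\mathcal N=|U|+|\nabla U|$ is positive on $\operatorname{supp}\mathcal LU$, and there
$$|\nabla^iU|\le2^{C_ij}\mathcal N,\qquad|\nabla^i\mathcal LU|\le2^{C_ij}e^{-\kappa2^j}\mathcal N.\tag{5.3}$$
Also $|U|\le Ce^{-c2^s}$ everywhere.

**Step 4: transfer to $\mathbb R^n$.** Fix $\gamma'>\gamma$. Identify the cylinder with the exterior of a ball by $|x|^{\gamma'}=2^s$ and $x/|x|\in\Sigma$. The form of $\mathcal L$ becomes
$$\int g^2A_0\nabla U\cdot\nabla U\,dx,\qquad g=(\lambda(s)/|x|)^{(n-2)/2},$$
where $A_0$ is symmetric and uniformly elliptic, with $\nabla^iA_0=O(|x|^{-i})$.

Put $L_0=\operatorname{div}(A_0\nabla)$, $V_0=-L_0g/g$ and $u=gU$. Then $V_0=O(|x|^{-2})$, $|u|\le Ce^{-|x|^\gamma}$, and
$$F:=(L_0+V_0)u=g^{-1}\operatorname{div}(g^2A_0\nabla U)=g^{-1}\frac{dm}{dx}\,\mathcal LU .$$

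Extend $A_0,V_0,u$ smoothly into the ball, keeping them real and $A_0$ positive definite. Extend $F$ as $(L_0+V_0)u$. Near the boundary sphere, $u$ and $\nabla u$ have no common zero, by (5.2).

We can arrange the same inside the ball. Take a cutoff $\psi$, supported in the open ball and equal to $1$ near the common zeros there. Replace $u$ by $u-c\psi$, where $c$ is a sufficiently small regular value of $u$. Such values exist by Sard's theorem.

**Step 5: removing the error.** Define
$$\sigma=-\frac F{u^2+A_0\nabla u\cdot\nabla u},$$
with $\sigma=0$ off $\operatorname{supp}F$. The denominator is positive on $\operatorname{supp}F$, so $\sigma$ is smooth.

The changes in Step 4 cost only powers of $|x|$, and $2^j\asymp|x|^{\gamma'}$. Hence (5.3) shows that $\sigma u$ and $A_0\nabla\sigma\cdot\nabla u$ are Schwartz functions. Since $F+\sigma A_0\nabla u\cdot\nabla u=-\sigma u^2$,
$$\operatorname{div}(e^{\sigma u}A_0\nabla u)=e^{\sigma u}\big(-V_0-\sigma u+A_0\nabla\sigma\cdot\nabla u\big)u .$$
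The theorem follows with
$$A=e^{\sigma u}A_0,\qquad V=e^{\sigma u}(V_0+\sigma u-A_0\nabla\sigma\cdot\nabla u).\qquad∎$$

## 6. Proof of Theorem 3

A compactly supported datum of finite smoothness emits an outgoing wave with a polynomial tail. We turn this tail into an incoming wave by means of a bounded oscillating potential.

It suffices to treat $n=1$. In higher dimensions take $\prod_ju(t,x_j)$, with potential $\sum_jV(t,x_j)$. Put $k=K+1$ and $\theta=y^2/2$.

**Step 1: reduction.** We will construct a real bounded $W$ and a nonzero smooth solution of
$$iv_s+v_{yy}+(y^2+W)v=0,\qquad(s,y)\in[-3,0]\times\mathbb R,\tag{6.1}$$
with three properties:

1. $e^{-i\theta}v(-3,\cdot)$ has compactly supported Fourier transform;
2. $v(0,\cdot)$ is purely imaginary;
3. $|\partial_y^jv|\le C_j\langle y\rangle^{j-k}$ for all $j$.

Given these, put $\lambda=2\sqrt{t(1-t)}$ and $s=\frac14\log\frac t{1-t}$, and define $t_0$ by $s(t_0)=-3$. For $t_0\le t\le1/2$ apply the lens transform
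$$u(t,x)=\lambda^{-1/2}e^{i\lambda'x^2/(4\lambda)}v(s,x/\lambda),\qquad V(t,x)=\lambda^{-2}W(s,x/\lambda).$$
Since $s'=\lambda^{-2}$ and $\lambda^3\lambda''=-4$, we get $iu_t+u_{xx}+Vu=0$.

Continue $u$ to $[0,t_0]$ by the free flow, with $V=0$. Then
$$u(0,z)=c\,e^{-iz^2/(4t_0)}\int e^{ixz/(2t_0)}e^{-ix^2/(4t_0)}u(t_0,x)\,dx .$$
We have $\frac{\lambda'}{4\lambda}+\frac1{2\lambda^2}=\frac1{4t}$, so property 1 shows that $u(0)$ is compactly supported.

By property 2, we may continue to $[1/2,1]$ by $u(t)=-\overline{u(1-t)}$ and $V(t)=V(1-t)$. Then $u(1)$ is compactly supported too. The norm bounds follow from property 3, because the free flow preserves $H^K\cap L^2(\langle x\rangle^{2K}dx)$.

**Step 2: an exact solution near $s=0$.** Let
$$r(y)=c_0\exp\Big(-2k\int_0^y\sin^2(z^2/2)\,\frac{dz}z\Big).$$
This function is smooth, positive and even, with $r'/r=O(\langle y\rangle^{-1})$ and $r''/r=O(1)$. Integration by parts shows that, for a suitable $c_0>0$,
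$$r^2=y^{-2k}\big(1+ky^{-2}\sin2\theta+O(y^{-4})\big)\qquad(y\to+\infty).\tag{6.2}$$

Put $W_1=2k\sin2\theta-r''/r$, which is real and bounded, and $\mathcal D=\partial_y^2+y^2+W_1$. From $2yr'+r=(1-4k\sin^2\theta)r$ we compute
$$\mathcal D(r\cos\theta)=(4k-1)\,r\sin\theta,\qquad\mathcal D(r\sin\theta)=r\cos\theta .$$
Let $p(s),q(s)$ solve $p'=-q$ and $q'=(4k-1)p$, with $p(0)=0$ and $q(0)=1$. Then
$$v_1=r(y)\big(p(s)\cos\theta+iq(s)\sin\theta\big)$$
solves (6.1) with $W=W_1$. It has properties 2 and 3. Its mass $\mathfrak m=\|v_1(s)\|^2$ is constant, since the current $2pq\,yr^2$ vanishes at infinity. Note also that
$$(p^2+q^2)'=4(2k-1)pq.\tag{6.3}$$
Choose $s_1\in(-1,0)$ such that $p,q>0$ on $[s_1,0)$.

**Step 3: the density at earlier times.** We redefine $p,q$ for $s<s_1$, keeping them smooth and positive and keeping (6.3). Write $p+iq=\sqrt Ne^{i\varphi}$ on $[s_1,0)$. Extend $\varphi$ smoothly to $[-3,0)$, with values in $(0,\pi/2)$ and with $\varphi=\pi/4$ for $s\le-1$. Then solve $N'=2(2k-1)N\sin2\varphi$. For $s\le-1$ this gives $p^2=q^2=c_1e^{(4k-2)s}$.

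Choose an even Schwartz function $\eta\ge0$ with $\int\eta=1$ and $\hat\eta$ compactly supported. Choose a smooth, positive, even $g$ that equals $y^{-k}-c_2y^{-k-2}$ for large $y$, where $c_2=\frac12k(k+1)\int z^2\eta\,dz$.

Then $G=\eta*g$ is positive and even, and $\hat G$ is compactly supported. By Taylor's formula,
$$G=y^{-k}(1+e(y)),\qquad e^{(j)}=O(y^{-4-j})\quad(y\to+\infty).$$
Put $G_s(y)=\mu e^{-s}G(\kappa e^{-2s}y)$, where $\mu,\kappa>0$ satisfy $\mu^2\kappa^{-1}\|G\|^2=\mathfrak m$ and $\mu^2\kappa^{-2k}=c_1$. Then, for $-3\le s\le-1$,
$$\|G_s\|^2=\mathfrak m,\qquad G_s^2=p^2y^{-2k}(1+O(y^{-4})).$$

Let $\zeta(s)\in[0,1]$ be smooth, with $\zeta=0$ for $s\le-2$ and $\zeta=1$ for $s\ge-1$. Define
$$\Pi=p^2\cos^2\theta+q^2\sin^2\theta,\qquad\tilde\varrho=(1-\zeta)G_s^2+\zeta r^2\Pi .$$
This density is positive and even. It has mass $\mathfrak m$ for $s\le-2$ and for $s\ge s_1$.

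To correct the mass in between, take an even cutoff $0\le\xi(y)\le1$ so wide that $\int(1-\xi)\tilde\varrho\,dy<\mathfrak m$ for all $s$. Put
$$\varrho=(1+c(s)\xi)\tilde\varrho,\qquad c(s)=\frac{\mathfrak m-\int\tilde\varrho\,dy}{\int\xi\tilde\varrho\,dy}>-1 .$$
Then $\varrho$ is smooth, positive and even for $-3\le s<0$, and has constant mass.

**Step 4: the phase and the potential.** Define
$$\mathcal J=\int_y^\infty\partial_s\varrho\,dz=-\int_0^y\partial_s\varrho\,dz,\qquad S=\int_0^y\frac{\mathcal J}{2\varrho}\,dz,\qquad v=\sqrt\varrho\,e^{iS}.$$
The continuity equation $\partial_s\varrho+2(\varrho S_y)_y=0$ holds. So $v$ solves (6.1) with the real potential
$$W=S_s+S_y^2-y^2-\frac{(\sqrt\varrho)_{yy}}{\sqrt\varrho}.\tag{6.4}$$

For $s\le-2$ we have $\partial_s\varrho=-2(y\varrho)_y$. Hence $S=\theta$ and $v=G_se^{i\theta}$, which gives property 1.

For $s_1\le s<0$ we have $\varrho=|v_1|^2$. The phase of $v_1$ is even, vanishes at $y=0$, and satisfies the same continuity equation. Hence $v=v_1$ and $W=W_1$ there, and both extend to $s=0$.

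**Step 5: $W$ is bounded.** Since $W$ is smooth and even, it suffices to consider $s\in[-3,s_1]$ and $y\to+\infty$. There $\Pi$ is bounded below. All remainders in (6.5) and (6.6) keep their order when differentiated in $s$.

For large $y$ we have $\varrho=\Pi R$, where $R=(1-\zeta)G_s^2/p^2+\zeta r^2$. By (6.2),
$$R=y^{-2k}\big(1+k\zeta y^{-2}\sin2\theta+O(y^{-4})\big),\qquad\frac{R_y}R=O(y^{-1}),\qquad\frac{R_{yy}}R=O(1).\tag{6.5}$$
Write $\Pi=\frac12(p^2+q^2)+b\cos2\theta$, with $b=\frac12(p^2-q^2)$. The function $\Pi\sin2\theta$ has mean zero in $\theta$. Integrating the oscillating terms by parts gives
$$\int_y^\infty\varrho\,dz=y^{1-2k}\Big[\frac{p^2+q^2}{2(2k-1)}-\frac b2y^{-2}\sin2\theta+O(y^{-4})\Big].$$
Differentiate in $s$, use (6.3), and divide by $2\varrho$. The result is
$$S_y=\frac{pq}\Pi\,y+\frac{F(s,\theta)}y+O(y^{-3}),\qquad F=-\frac{(b'/4+k\zeta pq)\sin2\theta}\Pi.\tag{6.6}$$

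Let $Z=p\cos\theta+iq\sin\theta$. Then $|Z|^2=\Pi$, $\partial_\theta\arg Z=pq/\Pi$ and $Z_{\theta\theta}+Z=0$. Therefore
$$\frac1\pi\int_0^\pi\frac{pq}\Pi\,d\theta=1,\qquad\frac{(\sqrt\Pi)_{\theta\theta}}{\sqrt\Pi}=\frac{p^2q^2}{\Pi^2}-1.\tag{6.7}$$

By the first identity, $\partial_s(pq/\Pi)$ is periodic in $\theta$ with mean zero. So is $\partial_sF$, which is odd. Since $y\,dy=d\theta$ and $dy/y=d\theta/(2\theta)$, integrating the $s$-derivative of (6.6) gives $S_s=O(1)$.

By (6.5), (6.6) and the second identity in (6.7),
$$S_y^2=\frac{p^2q^2}{\Pi^2}y^2+O(1),\qquad\frac{(\sqrt\varrho)_{yy}}{\sqrt\varrho}=\Big(\frac{p^2q^2}{\Pi^2}-1\Big)y^2+O(1).$$
The terms of order $y^2$ in (6.4) cancel, so $W$ is bounded.

Finally, on $[-3,s_1]$ we have
$$\varrho\asymp\langle y\rangle^{-2k},\qquad|\partial_y^j\varrho|+|\partial_y^j\partial_s\varrho|\le C_j\langle y\rangle^j\varrho,\qquad|\mathcal J|\le C\langle y\rangle\varrho .$$
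Hence $|\partial_y^jS|\le C_j\langle y\rangle^j$ for $j\ge1$, and property 3 follows. ∎

## References

1. N. Aronszajn, A. Krzywicki, J. Szarski, *A unique continuation theorem for exterior differential forms on Riemannian manifolds*, Ark. Mat. 4 (1962).
2. J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).
3. B. Davey, C. Jeznach, *Optimal rates of decay at infinity for solutions to Schrödinger equations*, arXiv:2607.07639.
4. L. Escauriaza, C. E. Kenig, G. Ponce, L. Vega, *Hardy's uncertainty principle, convexity and Schrödinger evolutions*, J. Eur. Math. Soc. 10 (2008), 883–907.
5. L. Escauriaza, C. E. Kenig, G. Ponce, L. Vega, *The sharp Hardy uncertainty principle for Schrödinger evolutions*, Duke Math. J. 155 (2010), 163–187.
6. L. Fanelli, Y. Song, Y. Wang, J. Zheng, R. Zhou, *Magnetic uncertainty in variable geometry*, arXiv:2604.20794.
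7. S. Federico, Z. Li, X. Yu, *On the uniqueness of variable coefficient Schrödinger equations*, arXiv:2211.03740.
8. N. Filonov, *Second-order elliptic equation of divergence form having a compactly supported solution*, J. Math. Sci. 106 (2001).
9. X.-M. Fu, T. Sun, *Compactly supported real scalar potentials realizing the Hardy uncertainty endpoint for Schrödinger evolutions*, arXiv:2609.20202.
10. L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
11. S. Krymskii, A. Logunov, F. Pagano, *Eigenfunctions with double exponential rate of localization*, preprint, 2025.
12. G. Lebeau, L. Robbiano, *Contrôle exact de l'équation de la chaleur*, Comm. Partial Differential Equations 20 (1995).
13. K. Miller, *Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with Hölder continuous coefficients*, Arch. Rational Mech. Anal. 54 (1974).
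14. J. von Neumann, E. Wigner, *Über merkwürdige diskrete Eigenwerte*, Phys. Z. 30 (1929).
15. A. Pliś, *On non-uniqueness in Cauchy problem for an elliptic second order differential equation*, Bull. Acad. Polon. Sci. 11 (1963).
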